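\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\kato}[1]{\|#1\|_{\mathcal{K}}}

\begin{document}

\title[The unique continuation of harmonic functions]{The unique continuation of harmonic functions under lower Ricci curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that weak unique continuation fails for harmonic functions on $\RCD$ spaces. For every $N>5$ there is an $\RCD(0,N)$ space, bi-Lipschitz to $\R^5$, and a non-zero harmonic function on a ball of this space which vanishes on a smaller ball. In dimension at least seven, the construction also rules out any three-ball inequality with dimensional constants on complete manifolds with non-negative Ricci curvature. Finally, we obtain compact $\RCD$ spaces with an eigenfunction vanishing on an open set.
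\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper asks whether a lower bound of Ricci curvature prevents a harmonic function from vanishing on an open set. A space has the \textbf{weak unique continuation property} if every harmonic function on a connected open set, which vanishes on a non-empty open subset, vanishes identically. The \textbf{strong} property draws the same conclusion from vanishing to infinite order at one point.

Both properties hold on smooth manifolds. Garofalo and Lin \cite{GL} derived them from the almost monotonicity of frequency, which only needs Lipschitz coefficients (see \cite{LM} for quantitative forms). For H\"older coefficients they fail, by the examples of Pli\'s \cite{Pl} and Miller \cite{Mi} (also see \cite{Ma}).

Limits of manifolds with a lower Ricci bound belong to the class of $\RCD(K,N)$ spaces \cite{AGS}, \cite{EKS}. Harmonic functions on these spaces are locally Lipschitz and satisfy a gradient estimate of Cheng--Yau type \cite{Ji}, but their unique continuation has been a long-standing open problem. Deng and Zhao \cite{DZ} proved the weak property on $\RCD(K,2)$ spaces. For $N\geq 4$ they disproved the strong property, by a harmonic function vanishing to infinite order at the tip of a metric horn. As far as we know, the weak property remained undecided for every $N>2$. Our main result answers the problem in the negative.

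\begin{theorem}\label{thm main}
Let $N>5$ and $\epsilon>0$. There are a continuous Riemannian metric $g$ and a continuous function $\omega$ on $\R^5$, with $|g-\Id|+|\omega-1|\leq\epsilon$, such that $(\R^5,d_g,\omega\,dx)$ is an $\RCD(0,N)$ space, and some ball $B_4(p)$ carries a harmonic function $u$ with
\[
u\equiv 0\ \text{ on } B_1(p),\qquad\qquad u\not\equiv 0\ \text{ on } B_2(p).
\]
Moreover, for every $K\in\R$ there is a compact $\RCD(K,N)$ space without the weak unique continuation property.
\end{theorem}

The quantitative form of weak unique continuation is the three-ball inequality
\[
\sup_{B_2(p)}|u|\leq C\Big(\sup_{B_1(p)}|u|\Big)^{\gamma}\Big(\sup_{B_4(p)}|u|\Big)^{1-\gamma}.
\]
On smooth manifolds with $Rc\geq 0$, one may hope that $C$ and $\gamma>0$ depend only on the dimension. The next theorem excludes this, even with another modulus of continuity in place of the power $\gamma$.

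\begin{theorem}\label{thm smooth}
For every $n\geq 7$, there are complete Riemannian manifolds $M_i^n$ with $Rc\geq 0$ and harmonic functions $u_i$ on $B_4(p_i)\subseteq M_i^n$, such that
\[
\sup_i\sup_{B_4(p_i)}|u_i|<\infty,\qquad \sup_{B_2(p_i)}|u_i|\geq 1,\qquad \lim_{i\to\infty}\sup_{B_1(p_i)}|u_i|=0.
\]
\end{theorem}

Filonov \cite{Fi} found an operator with H\"older coefficients which has a compactly supported eigenfunction. A similar phenomenon occurs under a lower Ricci bound.

\begin{theorem}\label{thm eigen}
For every $N>6$ and $K<0$, there is an $\RCD(K,N)$ space, bi-Lipschitz to the flat torus $\mathbb{T}^6$, on which a non-zero eigenfunction of the Laplacian vanishes on a non-empty open set.
\end{theorem}

Our construction can be compared at two points with Xu's study \cite{Xu} of harmonic functions through gradient estimate and frequency.

In the sharp gradient estimate \cite[Lemma 3.3]{Xu}, the squared gradient in Bochner's formula is multiplied by a factor. This factor enters only through its gradient and its Laplacian, so it can be chosen by a scalar differential inequality. We choose such a factor to cancel negative curvature, while keeping the same harmonic functions. This operation is known as time change. Its effect on curvature was computed by Sturm \cite{St}, and its use for curvature with small Kato norm is due to Carron, Mondello and Tewodrose \cite{CMT}.

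In \cite[Lemma 4.2, Proposition 4.7]{Xu}, the defect of monotonicity of frequency is a geometric error integrated against $|\nabla u|^2$. An error which is small on average is harmless there, because a doubling bound keeps $|\nabla u|^2$ from concentrating. In contrast, we construct solutions whose energy does concentrate where the error is. As in \cite{Pl} and \cite{Mi}, our solution is handed from one oscillating mode to the next along infinitely many slabs. In those examples the coefficients change across the whole slab, and their second derivatives are not integrable. The new point is that, up to exponentially small corrections, it suffices to change them in very thin tubes of codimension three, which guide an intermediate mode. Concentrated modes were used earlier by Wolff \cite{Wo}, in a counterexample to strong unique continuation with first order terms.

The paper has two parts. Part I turns an elliptic operator into an $\RCD$ space, when the second derivatives of its coefficients have small Kato norm. In Part II, we construct the guided mode in section 4, and use it to drive the frequency to infinity in section 5. The three theorems are proved in section 6.

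\section*{Part I. From elliptic operators to lower Ricci bounds}

We write $D$, $\dv$ and $\Delta$ for the Euclidean derivative, divergence and Laplacian. For a smooth weighted manifold $(M^n,g,e^{-\Psi}d\mathrm{vol}_g)$ and $N>n$, the curvature term of Bochner's inequality with dimension $N$ is
\[
Rc_N=Rc+\nabla^2\Psi-\frac{d\Psi\otimes d\Psi}{N-n}.
\]
We need only two facts about $\RCD$ spaces.
\begin{enumerate}
\item[(R1)] A complete smooth weighted manifold with $Rc_N\geq Kg$, whose boundary is empty or convex, is an $\RCD(K,N)$ space \cite{EKS}, \cite{Ha}.
\item[(R2)] The class $\RCD(K,N)$ is closed under pointed measured Gromov--Hausdorff convergence \cite{EKS}, \cite{GMS}.
\end{enumerate}
A function $u\in W^{1,2}_{loc}(\Omega)$ is \textbf{harmonic} if $\int\langle\nabla u,\nabla\phi\rangle\,d\m=0$ for all Lipschitz $\phi$ with compact support in $\Omega$. All our spaces are manifolds with a continuous metric $g$ and a continuous positive density. Near any point, such a metric is bi-Lipschitz to a constant one, with constant arbitrarily close to $1$. Hence $W^{1,2}_{loc}$ is the usual Sobolev space, and $\langle\nabla u,\nabla\phi\rangle=g^{-1}Du\cdot D\phi$ almost everywhere.

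\section{Bochner's formula and the conformal factor}

The following lemma is a form of the computation in \cite{St} and \cite{CMT}. We give the short proof.

\begin{lemma}\label{lem factor}
For $N>5$ there is $\Lambda=\Lambda(N)\geq 1$ with the following property. Let $A$ be a smooth symmetric matrix field on $\R^5$ with $|A-\Id|\leq\frac12$, let $L=\dv(AD\,\cdot)$, and let $h>0$ be smooth. Put
\[
\omega=h^{2/\Lambda},\qquad g=\omega A^{-1},\qquad \m=\omega\,dx.
\]
Then $(\R^5,g,\m)$ satisfies
\begin{equation}\label{eq Rc}
Rc_N\geq\Big\{-\frac{Lh}{\Lambda h}-\Lambda\big(|D^2A|+|DA|^2\big)\Big\}A^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $g_0=A^{-1}$, $\psi=\frac12\ln\det g_0$ and $f=\Lambda^{-1}\ln h$. Covariant derivatives and inner products without subscript refer to $g_0$. We have $L=\Delta_{g_0}-\langle\nabla\psi,\nabla\,\cdot\rangle$, $g=e^{2f}g_0$, and $\m=e^{-\Psi}d\mathrm{vol}_g$ with $\Psi=\psi+3f$. The formulas for a conformal change give
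\begin{align*}
Rc(g)&=Rc(g_0)-3\nabla^2f+3\,df\otimes df-\big(\Delta_{g_0}f+3|\nabla f|^2\big)g_0,\\
\nabla_g^2\Psi&=\nabla^2\psi+3\nabla^2f-df\otimes d\Psi-d\Psi\otimes df+\langle\nabla f,\nabla\Psi\rangle g_0.
\end{align*}
The Hessian of $f$ cancels in the sum, and
\[
Rc_N=Rc(g_0)+\nabla^2\psi-(Lf)g_0-3\,df\otimes df-df\otimes d\psi-d\psi\otimes df-\frac{d\Psi\otimes d\Psi}{N-5}.
\]
Note $|Rc(g_0)|+|\nabla^2\psi|+|\nabla\psi|^2\leq C(|D^2A|+|DA|^2)$. Hence there is $\Lambda(N)\geq 1$ such that, for any function $f$,
\[
Rc_N\geq-\Big\{Lf+\Lambda|\nabla f|^2+\Lambda\big(|D^2A|+|DA|^2\big)\Big\}g_0.
\]
For $h=e^{\Lambda f}$ we have $Lh=\Lambda h\,(Lf+\Lambda|\nabla f|^2)$, which gives \eqref{eq Rc}.
\end{proof}

\section{Kato norm and limit spaces}

For a measurable function $V\geq 0$ on $\R^5$, define its \textbf{Kato norm}
\[
\kato{V}=\sup_{x\in\R^5}\int_{|x-x'|\leq 1}\frac{V(x')}{|x-x'|^3}\,dx'.
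\]
We call a sequence of smooth symmetric matrix fields $A_i$ on $\R^5$ \textbf{$\epsilon$-admissible}, if it converges uniformly, $|A_i-\Id|\leq\epsilon$, and there is $V$ independent of $i$ with
\begin{equation}\label{eq admissible}
|D^2A_i|+|DA_i|^2\leq V,\qquad \kato{V}\leq\epsilon,\qquad \lim_{s\to\infty}\kato{(V-s)^+}=0.
\end{equation}

\begin{prop}\label{prop limit}
Let $N>5$, let $\epsilon>0$ be small depending on $N$, and let $A_i\to A$ be $\epsilon$-admissible. After passing to a subsequence, there are smooth functions $\omega_i$ with $1\leq\omega_i\leq 1+C(N)\epsilon$, converging locally uniformly to a function $\omega$, such that $g_i=\omega_iA_i^{-1}$ and $\m_i=\omega_i\,dx$ satisfy:
\begin{enumerate}
\item[(a)] $Rc_N\geq-g_i$, and every common period of the $A_i$ is a period of the $\omega_i$.
\end{enumerate}
If $A_i=\Id$ on $\{|x|\geq 20\}$, then instead of (a) we can arrange:
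\begin{enumerate}
\item[(b)] $Rc_N\geq 0$ on $\R^5$, and $Rc_N\geq\frac{\epsilon}{4}g_i$ on $\{|x|\leq 40\}$.
\end{enumerate}
With $g=\omega A^{-1}$, the space $(\R^5,d_g,\omega\,dx)$ is $\RCD(-1,N)$ in case (a) and $\RCD(0,N)$ in case (b). Its harmonic functions are the weak solutions of $\dv(ADu)=0$.
\end{prop}

\begin{proof}
\textbf{Step (1)}. In case (a), let $\mu=1$ and $\xi\equiv 1$. In case (b), let $\mu=0$, and let $0\leq\xi\leq 1$ be a smooth function equal to $1$ on $\{|x|\leq 40\}$ and supported in $\{|x|\leq 50\}$.

By Aronson's estimate \cite{Ar}, the heat kernel of $L_i=\dv(A_iD\,\cdot)$ at time $s$ is at most $Cs^{-5/2}e^{-c|x-x'|^2/s}$, with universal constants. Hence the kernel of the Green operator $G_i=\int_0^\infty e^{-\mu s}e^{sL_i}ds$ is at most $C|x-x'|^{-3}e^{-c\mu|x-x'|}$. The integral of $f\geq 0$ over any unit ball is at most $\kato{f}$. Covering $\R^5$ by unit balls, we get
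\begin{equation}\label{eq Green}
0\leq G_if\leq C\kato{f},\qquad\text{if } f\geq 0 \text{ is supported in }\operatorname{supp}\xi.
\end{equation}

Define the smooth functions
\begin{equation}\label{eq h}
V_i=\xi\big(|D^2A_i|^2+|DA_i|^4+\epsilon^2\big)^{\frac12},\qquad h_i=1+6\Lambda^2G_iV_i,\qquad \omega_i=h_i^{2/\Lambda}.
\end{equation}
In case (a) they inherit the periods of $A_i$. We have $\epsilon\xi\leq V_i\leq V+\epsilon$ and $|D^2A_i|+|DA_i|^2\leq 2V_i$. From \eqref{eq Green}, $1\leq h_i\leq 1+C(N)\epsilon\leq 2$. Since $-L_ih_i=6\Lambda^2V_i-\mu(h_i-1)$, the bracket in \eqref{eq Rc} is at least
\[
3\Lambda V_i-C(N)\mu\epsilon-2\Lambda V_i\geq\epsilon\xi-C(N)\mu\epsilon.
\]
As $\frac14g_i\leq A_i^{-1}\leq g_i$, the curvature bounds in (a) and (b) follow.

\textbf{Step (2)}. Write $V_i=\min\{V_i,s\}+(V_i-s)^+$. For fixed $s$, the functions $G_i\min\{V_i,s\}$ are locally H\"older continuous uniformly in $i$, by \eqref{eq Green} and the De Giorgi--Nash estimate \cite[Theorem 8.24]{GT}. By \eqref{eq admissible} and \eqref{eq Green}, $G_i(V_i-s)^+\to 0$ as $s\to\infty$, uniformly in $x$ and $i$. So $\{h_i\}$ is locally equicontinuous, and a subsequence converges locally uniformly.

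The metrics $g_i$ are uniformly equivalent to the Euclidean one, and $g_i\to g$, $\omega_i\to\omega$ locally uniformly. Hence the distances converge locally uniformly and the measures converge weakly. Now (R1) and (R2) apply. The last assertion follows from
\[
\langle\nabla u,\nabla\phi\rangle_g\,\omega\,dx=ADu\cdot D\phi\,dx.\qedhere
\]
\end{proof}

\section*{Part II. Harmonic functions with unbounded frequency}

In this part, points of $\R^5$ are written as $x=(t,z,y)\in\R\times\R\times\R^3$. Our model is the harmonic function $e^{-\tau t}\cos(\tau y_1)$. Its frequency, that is, the ratio of its energy beyond a hyperplane $\{t=\mathrm{const}\}$ to its squared $L^2$ norm on that hyperplane (both per period), equals $\tau$. We will make $\tau$ tend to infinity while $t$ stays bounded.

In sections 4 and 5, the positive constants $c$, $C$ and the constants in $O(\cdot)$ are universal.

\section{A positive solution guided by thin tubes}

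Let $\sigma>0$ be smaller than a suitable universal constant, and assume
\begin{equation}\label{eq parameters}
\sigma^2\leq\ell\leq 2\sigma^2,\qquad w=\sigma^{20},\qquad k\geq\sigma^{-21},\qquad P=k\sigma^2.
\end{equation}
Then
\begin{equation}\label{eq large}
kw\geq\sigma^{-1},\qquad\qquad k\sigma\ell\geq\sigma P\geq k^{6/7}.
\end{equation}
The tubes have spacing $\ell$ and radius $w$. Their cross section is
\[
\mathcal{T}=\{y\in\R^3:\ \mathrm{dist}(y,\ell\Z^3)\leq w\}.
\]

\begin{lemma}\label{lem guided}
There is a smooth function $\Phi(t,y)>0$ on $[\frac12,10]\times\R^3$, which is $\ell\Z^3$-periodic in $y$, such that
\begin{gather}
\ln\Phi=-kt-\frac{P}{2t}+O(\sigma P),\label{eq size}\\
\partial_t\Phi\leq-ck\Phi,\qquad\qquad |D^\nu\Phi|\leq Ck^\nu\Phi\quad(\nu\leq 3).\label{eq derivative}
\end{gather}
Furthermore $(\partial_t^2+\Delta_y)\Phi=k^2(1+b)\Phi$, where
\begin{equation}\label{eq b}
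|D^\nu b|\leq C\sigma^2w^{-\nu}\,\mathbf{1}_{\mathcal{T}}(y)\qquad(\nu\leq 2).
\end{equation}
\end{lemma}

The main term of \eqref{eq size} is strictly concave in $t$. So the decay of $\Phi$ speeds up for every $y$, although the equation is changed only in the tubes.

\begin{proof}
\textbf{Step (1)}. The modified Bessel function $K_0$ can be written as
\[
K_0(s)=e^{-s}\kappa(s),\qquad\qquad\kappa(s)=\int_0^\infty\frac{e^{-v}\,dv}{\sqrt{v(2s+v)}}.
\]
Thus $\kappa$ is decreasing, and for $s\geq 1$ we have $cs^{-1/2}\leq\kappa\leq Cs^{-1/2}$ and $|\kappa^{(\nu)}|\leq C_\nu s^{-\nu}\kappa$. For $t\in[\frac12,10]$ and $r>0$, define
\[
R(t,r)=\sqrt{t^2+(r+\sigma)^2},\qquad\qquad W(t,r)=\frac{K_0(kR)}{r}.
\]
Since $(\partial_t^2+\partial_r^2)K_0(kR)=k^2K_0(kR)$, we have
\begin{equation}\label{eq W}
W_{tt}+W_{rr}+\frac2rW_r=k^2W.
\end{equation}
Also
\begin{equation}\label{eq log W}
\ln W=-kR+\ln\kappa(kR)-\ln r.
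\end{equation}
Because $R\geq\frac12$, each derivative of positive order of $R$ and of $\ln\kappa(kR)$ is universally bounded. Hence $|D^\nu W|\leq C_\nu k^\nu W$ for $r\geq\frac w2$. From $\partial_rR\geq\frac{\sigma}{11}$ and the monotonicity of $\kappa$,
\begin{equation}\label{eq monotone}
\partial_r\ln W\leq-\frac{k\sigma}{11},\qquad\qquad\partial_t\ln W\leq-\frac{kt}{R}.
\end{equation}

\textbf{Step (2)}. Fix a smooth function $\bar\rho$ on $\R^3$, equal to $|y|$ for $|y|\geq 1$ and with values in $[\frac12,1]$ for $|y|\leq 1$. Let $\rho(y)=w\bar\rho(y/w)$. Then $\rho\geq\frac w2$, and $|D^\nu\rho|\leq C_\nu w^{1-\nu}$ for $\nu\geq 1$. Define
\[
\rho_a(y)=\rho(y-\ell a),\qquad\qquad\Phi(t,y)=\sum_{a\in\Z^3}W\big(t,\rho_a(y)\big).
\]
Let $\rho_*=\min_a\rho_a$, so that $\frac w2\leq\rho_*\leq\ell$. For each integer $m\geq 1$, at most $Cm^3$ indices $a$ satisfy $\rho_a\leq\rho_*+m\ell$. From \eqref{eq monotone} and \eqref{eq large},
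\begin{equation}\label{eq tail}
\sum_{a:\ \rho_a\geq\rho_*+\ell/2}W(t,\rho_a)\leq Ce^{-ck^{6/7}}W(t,\rho_*),\qquad W(t,\rho_*)\leq\Phi\leq CW(t,\rho_*).
\end{equation}
By the chain rule, every term satisfies
\begin{equation}\label{eq term}
\big|D^\nu[W(t,\rho_a)]\big|\leq C_\nu k^\nu W(t,\rho_a).
\end{equation}
So the series converges locally uniformly with all derivatives, and the second estimate of \eqref{eq derivative} holds. All terms are decreasing in $t$, hence
\[
\partial_t\Phi\leq W_t(t,\rho_*)\leq-\frac k2W(t,\rho_*)\leq-ck\Phi.
\]
Since $\rho_*\leq 2\sigma^2$, we have $R(t,\rho_*)=t+\frac{\sigma^2}{2t}+O(\sigma^3)$. At $r=\rho_*$, the last two terms of \eqref{eq log W} are $O(\ln k)$, which is $O(\sigma P)$ by \eqref{eq large}. This proves \eqref{eq size}.

\textbf{Step (3)}. By \eqref{eq W}, $b=0$ for $y\notin\mathcal{T}$. By periodicity it remains to consider $|y|\leq w$, where only the term $a=0$ fails to solve the unperturbed equation. Put $\eta=\frac{W_r}{kW}$. From \eqref{eq W},
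\begin{equation}\label{eq formula b}
b=\frac{W(t,\rho)}{\Phi}\Big\{\Big(\eta^2+\frac{\eta_r}{k}\Big)\big(|D\rho|^2-1\big)+\frac{\eta}{k}\Big(\Delta_y\rho-\frac2\rho\Big)\Big\},
\end{equation}
where $\eta$ and $\eta_r$ are evaluated at $(t,\rho(y))$. By \eqref{eq log W},
\[
\eta=-\frac{r+\sigma}{R}+\frac1k\,\partial_r\ln\kappa(kR)-\frac{1}{kr}.
\]
Using $w\leq\sigma$ and $kw\geq\sigma^{-1}$, we get $|D^\nu\eta|\leq C\sigma w^{-\nu}$ for $\frac w2\leq r\leq w$ and $\nu\leq 3$. Using $kw\geq\sigma^{-1}$ once more, the derivatives of order $\nu\leq 2$ of the bracket in \eqref{eq formula b} are at most $C\sigma^2w^{-\nu}$.

For $|y|\leq w$, we have $\rho_*=\rho$, and $\rho_a\geq\rho+\frac\ell2$ for all $a\neq 0$. By \eqref{eq tail} and \eqref{eq term}, the function
\[
1-\frac{W(t,\rho)}{\Phi}=\frac1\Phi\sum_{a\neq 0}W(t,\rho_a)
\]
has $C^2$ norm at most $Ck^2e^{-ck^{6/7}}\leq C$ there. This proves \eqref{eq b}.
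\end{proof}

\section{The increase of frequency}

We first raise the frequency from $\alpha$ to $\beta$ across one slab.

\begin{lemma}\label{lem slab}
Assume \eqref{eq parameters} and
\begin{equation}\label{eq alpha beta}
\Big|\alpha-k\Big(1-\frac{\sigma^2}{24}\Big)\Big|\leq 1,\qquad\qquad\Big|\beta-k\Big(1-\frac{\sigma^2}{64}\Big)\Big|\leq 1.
\end{equation}
Then there are a smooth symmetric matrix field $A$, a smooth solution $u$ of $\dv(ADu)=0$ on $\R^5$, and $\theta\in(0,e^{-k}]$, such that:
\begin{enumerate}
\item[(a)] $u=e^{-\alpha t}\cos(\alpha y_1)$ for $t\leq 1$, and $u=\theta e^{-\beta(t-10)}\cos(\beta y_1)$ for $t\geq 9$;
\item[(b)] $|u|+|Du|\leq Ck$ for $t\geq 0$;
\item[(c)] $A=\Id$ unless $\frac12<t<\frac{19}{2}$, and
\[
|D^\nu(A-\Id)|\leq C\sigma^2w^{-\nu}\mathbf{1}_{\mathcal{T}}(y)+k^{-1}\qquad(\nu\leq 2);
\]
\item[(d)] every common integer multiple of $\ell,\frac{2\pi}{\alpha},\frac{2\pi}{\beta},\frac{2\pi}{k}$ is a period of $A$ and $u$ in each of $z,y_1,y_2,y_3$.
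\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step (1)}. With $\Phi$ from Lemma \ref{lem guided}, define three modes by
\begin{align*}
v_1&=\Phi_1\cos(\alpha y_1), & v_2&=\Phi_2\cos(kz), & v_3&=\Phi_3\cos(\beta y_1),\\
\Phi_1&=e^{-\alpha t}, & \Phi_2&=e^{P/3}\Phi(t,y), & \Phi_3&=e^{7P/48-\beta t}.
\end{align*}
No amplitude $\Phi_m$ depends on the variable in its own cosine, and $\partial_t\Phi_m\leq-ck\Phi_m$. Differentiating in $t$ and in that variable, and using \eqref{eq derivative}, we get for $t\in[\frac12,10]$
\begin{equation}\label{eq modes}
|Dv_m|\geq ck\Phi_m,\qquad\qquad|D^\nu v_m|\leq Ck^\nu\Phi_m\quad(\nu\leq 3).
\end{equation}
From \eqref{eq size} and \eqref{eq alpha beta},
\[
\frac1P\ln\frac{\Phi_1}{\Phi_2}=\frac{(t-2)(t-6)}{24t}+O(\sigma),\qquad
\frac1P\ln\frac{\Phi_3}{\Phi_2}=\frac{(t-4)(t-8)}{64t}+O(\sigma).
\]
Let $I_1=(1,\frac32)$, $I_2=(\frac92,\frac{11}{2})$ and $I_3=(\frac{17}{2},9)$. As $\sigma$ is small, for all $y$ we have
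\begin{equation}\label{eq domination}
\begin{aligned}
\Phi_2&\leq e^{-cP}\Phi_1&&\text{ if } t\in I_1,\\
\Phi_1+\Phi_3&\leq e^{-cP}\Phi_2&&\text{ if } t\in I_2,\\
\Phi_2&\leq e^{-cP}\Phi_3&&\text{ if } t\in I_3.
\end{aligned}
\end{equation}

\textbf{Step (2)}. Fix smooth functions $\chi_0,\dots,\chi_3$ of $t$, with values in $[0,1]$, as follows.
\begin{itemize}
\item $\chi_0=1$ on $[1,9]$, and $\chi_0$ has compact support in $(\frac12,\frac{19}{2})$.
\item $\chi_1=1$ near $(-\infty,\frac92]$, $\chi_1=0$ near $[\frac{11}{2},\infty)$, and $\chi_3=1-\chi_1$.
\item $\chi_2=1$ near $[\frac32,\frac{17}{2}]$, and $\chi_2$ has compact support in $(1,9)$.
\end{itemize}
Let $e_z$ and $e_{y_1}$ be the coordinate vectors, and define
\[
u=\chi_1v_1+\chi_2v_2+\chi_3v_3,\qquad\qquad A_0=\Id+\chi_0\,b\;e_z\otimes e_z.
\]
Then (a) holds with $\theta=e^{7P/48-10\beta}\leq e^{-k}$. For $t\geq 0$ we have $\Phi_m\leq 1$ on the support of $\chi_m$, which gives (b).

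The modes $v_1,v_3$ are harmonic and independent of $z$, so they solve $\dv(A_0Dv)=0$. By Lemma \ref{lem guided}, $v_2$ solves the same equation for $1\leq t\leq 9$. Hence
\[
\dv(A_0Du)=\sum_{m=1}^3(2\chi_m'\partial_t+\chi_m'')v_m=\dv F,\qquad F=\sum_{m=1}^3(2\chi_m'\partial_t+\chi_m'')X_m,
\]
where
\[
X_1=\Phi_1\frac{\sin(\alpha y_1)}{\alpha}e_{y_1},\qquad X_2=\Phi_2\frac{\sin(kz)}{k}e_z,\qquad X_3=\Phi_3\frac{\sin(\beta y_1)}{\beta}e_{y_1}.
\]

\textbf{Step (3)}. The field $F$ vanishes unless $t$ lies in a compact subset of $I_1\cup I_2\cup I_3$. For $t\in I_m$ we have $\chi_m=1$, and every other mode present in $u$ is controlled by \eqref{eq domination}. So \eqref{eq derivative} and \eqref{eq modes} give, for $t\in I_m$ and $\nu\leq 2$,
\begin{equation}\label{eq error}
|Du|\geq ck\Phi_m,\qquad|D^{\nu+1}u|\leq Ck^{\nu+1}\Phi_m,\qquad|D^\nu F|\leq Ck^\nu e^{-cP}\Phi_m.
\end{equation}
For $t\in I_1\cup I_2\cup I_3$, define
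\[
E=\frac{(F\cdot Du)\,Du\otimes Du}{|Du|^4}-\frac{F\otimes Du+Du\otimes F}{|Du|^2},
\]
and let $E=0$ elsewhere. Then $E$ is smooth and symmetric, and $EDu=-F$. Therefore $A=A_0+E$ satisfies $\dv(ADu)=0$.

The matrix $E$ is linear in $F$ and homogeneous of degree $-1$ in $Du$. From \eqref{eq error} and \eqref{eq large},
\[
|D^\nu E|\leq Ck^{\nu-1}e^{-cP}\leq k^{-1}\qquad(\nu\leq 2).
\]
Together with \eqref{eq b}, this proves (c). Property (d) is clear from the formulas.
\end{proof}

Next we place infinitely many rescaled slabs side by side.

\begin{prop}\label{prop sequence}
For any $\epsilon>0$, there are $T\in(1,\frac{11}{10})$, a positive integer $\tau$, an $\epsilon$-admissible sequence $A_i\to A$, and smooth solutions $u_i$ of $\dv(A_iDu_i)=0$ on $\R^5$, such that:
\begin{enumerate}
\item[(a)] $A_i$ and $u_i$ are $2\pi$-periodic in $z,y_1,y_2,y_3$;
\item[(b)] $A_i=\Id$ unless $1<t<T$, and $u_i=e^{-\tau(t-1)}\cos(\tau y_1)$ for $t\leq 1$;
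\item[(c)] $\|u_i-u\|_{C^1(\R^5)}\to 0$, where $u$ is a weak solution of $\dv(ADu)=0$ with $u=0$ for $t\geq T$;
\item[(d)] the function $V$ in \eqref{eq admissible} is supported in $\{1\leq t\leq T\}$, and it also satisfies $|A_i-\Id|+|DA_i|\leq V$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step (1)}. Let $J$ be a large integer. For $j\geq J$, put
\[
\sigma_j=j^{-1/4},\qquad w_j=\sigma_j^{20},\qquad\delta_j=\sigma_j^8=j^{-2},\qquad t_J=1,\qquad t_{j+1}=t_j+10\delta_j.
\]
Then $T=\lim t_j<\frac{11}{10}$. Choose $\ell_j\in[\sigma_j^2,2\sigma_j^2]$ such that $\frac{2\pi}{\delta_j\ell_j}$ is an integer.

We define integers $\tau_j\geq j^8$ by induction, starting from $\tau=\tau_J=J^8$. Given $\tau_j$, let $\alpha_j=\delta_j\tau_j\geq\sigma_j^{-24}$. Choose first $k_j\in\delta_j\Z$ and then $\beta_j\in\delta_j\Z$ satisfying \eqref{eq alpha beta}, and put $\tau_{j+1}=\beta_j/\delta_j$. We have $\alpha_j\leq\beta_j\leq k_j\leq 2\alpha_j$, so \eqref{eq parameters} holds. Since $\frac1{24}-\frac1{64}>\frac1{50}$, for large $J$ we get
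\[
\frac{\tau_{j+1}}{\tau_j}=\frac{\beta_j}{\alpha_j}\geq 1+\frac{1}{50\sqrt j}\geq\Big(1+\frac1j\Big)^8,
\]
which completes the induction.

Let $A^{(j)},u^{(j)},\theta_j$ be given by Lemma \ref{lem slab} for these parameters. Put $a_J=1$ and $a_{j+1}=\theta_ja_j$. On the slab $S_j=\{t_j\leq t<t_{j+1}\}$, define
\[
A=A^{(j)}\Big(\frac{t-t_j}{\delta_j},\frac{z}{\delta_j},\frac{y}{\delta_j}\Big),\qquad
u=a_j\,u^{(j)}\Big(\frac{t-t_j}{\delta_j},\frac{z}{\delta_j},\frac{y}{\delta_j}\Big).
\]
For $t\leq 1$, let $A=\Id$ and $u=e^{-\tau(t-1)}\cos(\tau y_1)$. For $t\geq T$, let $A=\Id$ and $u=0$. On both sides of $\{t=t_j\}$ and close to it, we have
\begin{equation}\label{eq junction}
A=\Id,\qquad\qquad u=a_je^{-\tau_j(t-t_j)}\cos(\tau_jy_1).
\end{equation}
For $i\geq J$, define $(A_i,u_i)$ as $(A,u)$ for $t\leq t_i$, and by \eqref{eq junction} with $j=i$ for $t\geq t_i$. These are smooth, solve $\dv(A_iDu_i)=0$, and satisfy (a) and (b).

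On $S_j$ we have $|A-\Id|\leq C\sigma_j^2$. So $A_i\to A$ uniformly, and $|A_i-\Id|\leq CJ^{-1/2}$. For $j>J$ we have $k_j\leq 2\alpha_j\leq 2k_{j-1}$, so $a_j\leq e^{-k_{j-1}}\leq e^{-k_j/2}$. By Lemma \ref{lem slab} (b) and $\delta_j^{-1}\leq k_j$, the $C^1$ norms of $u$ on $S_j$ and of $u_j$ on $\{t\geq t_j\}$ are at most $Ck_j^2e^{-k_j/2}$, which tends to $0$. Hence $u$ is $C^1$ and $\|u_i-u\|_{C^1}\to 0$. Passing to the limit in the equation, we get (c).

\textbf{Step (2)}. It remains to find $V$. The tubes in $S_j$ have radius $r_j=\delta_jw_j$ and spacing $s_j=\delta_j\ell_j$. Their union is
\[
\mathcal{T}_j=\Big\{t_j+\frac{\delta_j}{2}\leq t\leq t_{j+1}-\frac{\delta_j}{2},\quad\mathrm{dist}(y,s_j\Z^3)\leq r_j\Big\}.
\]
From Lemma \ref{lem slab} (c) and $k_j\geq\delta_j^{-2}$,
\[
|A_i-\Id|+|DA_i|+|DA_i|^2+|D^2A_i|\leq V:=C\sum_{j\geq J}U_j,\qquad U_j=\frac{\sigma_j^2}{r_j^2}\mathbf{1}_{\mathcal{T}_j}+\mathbf{1}_{S_j}.
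\]

Fix $x\in\R^5$. For any $U\geq 0$, Fubini's theorem gives
\begin{equation}\label{eq Fubini}
\int_{|x-x'|\leq 1}\frac{U(x')}{|x-x'|^3}\,dx'\leq C\int_0^2\Big(\int_{|x-x'|\leq r}U\Big)\frac{dr}{r^4}.
\end{equation}
A ball of radius $r$ meets $S_j$ in volume at most $C\delta_jr^4$. So $\mathbf{1}_{S_j}$ contributes at most $C\delta_j$ to \eqref{eq Fubini}.

The same ball meets at most $C(1+r/s_j)^3$ tubes, each in volume at most $Cr_j^3\,r\min\{r,\delta_j\}$. Note $\sigma_j^2r_j\delta_js_j^{-3}\leq\sigma_j^8=\delta_j$. Hence
\begin{equation}\label{eq mass}
\frac{\sigma_j^2}{r_j^2}\,\big|\mathcal{T}_j\cap\{|x-x'|\leq r\}\big|\leq
\begin{cases}
C\sigma_j^2r_j^{-2}r^5, & r\leq r_j,\\
C\sigma_j^2r_jr^2, & r_j\leq r\leq s_j,\\
C\delta_jr^4, & r\geq s_j.
\end{cases}
\end{equation}
The third range contributes at most $C\delta_j$ to \eqref{eq Fubini}. The first two contribute at most $C\sigma_j^2$. They contribute nothing if $x\notin S_j$, because $s_j<\frac{\delta_j}{2}$. The point $x$ lies in at most one slab, so for every $i\geq J$,
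\[
\Big\|\sum_{j\geq i}U_j\Big\|_{\mathcal{K}}\leq C\sup_{j\geq i}\sigma_j^2+C\sum_{j\geq i}\delta_j\leq Ci^{-1/2}.
\]
Thus $\kato{V}\leq\epsilon$ for large $J$. Each $U_j$ is bounded, so the same estimate gives $\kato{(V-s)^+}\to 0$ as $s\to\infty$.
\end{proof}

\section{Harmonic functions and eigenfunctions vanishing on open sets}

\begin{proof}[Proof of Theorem \ref{thm main}]
\textbf{Step (1)}. Take $A_i,u_i,u$ from Proposition \ref{prop sequence} with a small parameter $\epsilon_1$. Fix a smooth function $0\leq\zeta\leq 1$, equal to $1$ on $\{|x|\leq 10\}$ and supported in $\{|x|<20\}$. By Proposition \ref{prop sequence} (d), the sequence $\Id+\zeta(A_i-\Id)$ is $\epsilon_2$-admissible, where $\epsilon_2=C\epsilon_1$.

Apply Proposition \ref{prop limit} (b) to this sequence. We get smooth $(g_i,\m_i)$ and an $\RCD(0,N)$ space $(\R^5,d_g,\omega\,dx)$, with $|g-\Id|+|\omega-1|\leq C(N)\epsilon_2\leq\epsilon$. On $\{|x|<10\}$, the function $u$ is harmonic for this space, and $u_i$ is harmonic for $(g_i,\m_i)$.

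Let $p=(\frac52,0,0)$ and $p'=(1,0,0)$. If $\epsilon_1$ is small, the balls of $g$ and of every $g_i$ satisfy
\begin{equation}\label{eq balls}
B_1(p)\subseteq\{t>T\},\qquad p'\in B_2(p),\qquad B_4(p)\subseteq\{|x|<10\}.
\end{equation}
Since $u=0$ for $t\geq T$ and $u(p')=1$, the first assertion follows.

\textbf{Step (2)}. On $\{20<|x|<40\}$, the functions $h_i$ of \eqref{eq h} satisfy $|h_i-1|+|\Delta h_i|\leq C(N)\epsilon_2$. So $|Dh_i|\leq C(N)\epsilon_2$ on the sphere $\{|x|=30\}$. Near this sphere $g_i=h_i^{2/\Lambda}\Id$. Hence for small $\epsilon_2$, the manifold $Y=\{|x|\leq 30\}$ has convex boundary with respect to $g_i$.

On $Y$ we have $Rc_N\geq\frac{\epsilon_2}{4}g_i$. By (R1) and (R2), $Y$ with the length metric of $g$ and the measure $\omega\,dx$ is a compact $\RCD(\frac{\epsilon_2}{4},N)$ space, and $u$ is still harmonic on $\{|x|<10\}$. Rescaling the metric, we get an $\RCD(K,N)$ space for any given $K$.
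\end{proof}

To remove the weight, we use the well-known warped product with a small sphere (see \cite{Lo}).

\begin{proof}[Proof of Theorem \ref{thm smooth}]
Let $q=n-5\geq 2$, and take $g_i,\m_i,u_i$ from Step (1) above with $N=n$. Write $\m_i=\varphi_i^q\,d\mathrm{vol}_{g_i}$. On $M_i=\R^5\times\mathbb{S}^q$, consider the complete metric $g_i+\gamma_i^2\varphi_i^2g_{\mathbb{S}^q}$, where $\gamma_i>0$ is a constant. Its Ricci tensor has no mixed terms. On horizontal vectors it equals
\[
Rc(g_i)-q\frac{\nabla^2\varphi_i}{\varphi_i}=Rc_N\geq 0,
\]
and on unit vertical vectors it equals
\[
\frac{q-1}{\gamma_i^2\varphi_i^2}-\frac{\Delta_{g_i}\varphi_i}{\varphi_i}-(q-1)\frac{|\nabla\varphi_i|^2}{\varphi_i^2}.
\]
Outside a compact set, $g_i=h_i^{2/\Lambda}\Id$, and $h_i$ is a Euclidean harmonic function with values in $[1,2]$. So for each $i$, the function $\varphi_i$ and the last two terms are bounded on $\R^5$. Choosing $\gamma_i$ small, we get $Rc\geq 0$ on $M_i$.

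On functions of the first factor, the Laplacian of $M_i$ is the weighted Laplacian of $(g_i,\m_i)$. The projection to $(\R^5,g_i)$ maps balls onto balls of the same radius. Let $p_i$ be a point over $p$, and lift $u_i$ to $M_i$. The conclusion follows from \eqref{eq balls}, $u_i(p')=1$ and the uniform convergence of $u_i$ to $u$.
\end{proof}

\begin{remark}
Taking $\gamma_i\to 0$, we see that for an integer $N\geq 7$, the $\RCD(0,N)$ space of Theorem \ref{thm main} is a limit of complete $N$-dimensional manifolds with $Rc\geq 0$ and rescaled volume measures. So weak unique continuation already fails on Ricci limit spaces.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm eigen}]
\textbf{Step (1)}. Take $A_i,A,u$ from Proposition \ref{prop sequence} with a small parameter $\epsilon$. Restrict them to $0\leq t\leq\pi$, extend them to $-\pi\leq t\leq 0$ by pulling back under the reflection $t\mapsto-t$, and then extend them $2\pi$-periodically in $t$. The new $A_i$ are smooth and $C\epsilon$-admissible, and they are defined on $\mathbb{T}^5=(\R/2\pi\Z)^5$.

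For $|t|\leq 1$, replace $u$ by $f(t)\cos(\tau y_1)$, where $f>0$ is smooth and $f=e^{-\tau(|t|-1)}$ for $\frac12\leq|t|\leq 1$. Then, weakly on $\mathbb{T}^5$,
\[
\dv(ADu)=-Qu,
\]
where $Q=\tau^2-f''/f$ for $|t|\leq 1$ and $Q=0$ elsewhere. The function $Q$ is smooth and supported in $\{|t|\leq\frac12\}$. Also $u=0$ for $T\leq|t|\leq\pi$.

Apply Proposition \ref{prop limit} (a) with $N-1$ in place of $N$. We get $g_i\to g$ and $\omega_i\to\omega$ on $\mathbb{T}^5$, with $Rc_{N-1}\geq-g_i$. On $\{|t|<1\}$ we have $A_i=\Id$, and by \eqref{eq h} the function $(1-\Delta)h_i$ is a constant independent of $i$. So $\omega_i\to\omega$ smoothly on compact subsets of $\{|t|<1\}$.

\textbf{Step (2)}. Choose $\lambda>\max|Q|$. Then $H=\lambda-Q/\omega$ is smooth and positive on $\mathbb{T}^5$. On $\mathbb{T}^6=\mathbb{T}^5\times(\R/2\pi\Z)$, with last coordinate $s$, consider the metrics $g_i+H^{-1}ds^2$ and the measures $\omega_i\,dx\,ds$.

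For $|t|>\frac12$ we have $H=\lambda$. There the space is a product with a circle, so $Rc_N\geq-1$. For $|t|\leq\frac34$, the metrics and densities converge smoothly, so $Rc_N$ is bounded below uniformly in $i$. By (R1) and (R2), the limit $(\mathbb{T}^6,g+H^{-1}ds^2,\omega\,dx\,ds)$ is an $\RCD(K',N)$ space for some $K'<0$.

Its Laplacian is $\omega^{-1}\dv(AD\,\cdot)+H\partial_s^2$, which sends $u\cos s$ to
\[
-\Big(\frac Q\omega+H\Big)u\cos s=-\lambda\,u\cos s.
\]
So $u\cos s$ is a non-zero eigenfunction vanishing on $\{T<|t|<\pi\}$. Rescaling the metric changes $K'$ to any given $K<0$.
\end{proof}

\begin{remark}
The dimension five comes from the variables $t,z$ and the codimension three of the tubes, which is used in \eqref{eq mass}. Our spaces are collapsed, in the sense that their dimension is less than $N$. The manifolds of Theorem \ref{thm smooth} do not have maximal volume growth, so they say nothing about the conjectures of Colding and Minicozzi on frequency discussed in \cite{Xu}.
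\end{remark}

The construction leaves the following cases undecided.

\begin{question}
Does weak unique continuation hold on $\RCD(K,N)$ spaces with $2<N\leq 5$? Does it hold on non-collapsed $\RCD$ spaces, or on Alexandrov spaces, of any dimension?
\end{question}

\end{document}
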